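\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\overline\partial}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\e}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Gc}{\mathcal G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Sobolev estimates for $\overline\partial$ on domains of finite type]
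{Sobolev estimates for the $\overline\partial$ equation on pseudoconvex domains of finite type in $\mathbb C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every smoothly bounded pseudoconvex domain of finite type in $\C^n$, we solve the $\db$ equation from $H^{s,p}$ to $H^{s+\e,p}$, in all form degrees, for all real $s$ and all $1<p\le 2$. The gain $\e>0$ is exactly the one that Catlin's weights give in $L^2$. We also show that the restriction $p\le2$ is necessary in each degree $q\le n-2$, and that for $n\ge3$ the solution must in general be allowed to depend on $p$. In particular, there is in general no homotopy formula with estimates for all $1<p\le 2$ at once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our main result extends the gain of derivatives in Catlin's subelliptic theorem from $L^2$ to $L^p$.

\begin{thm}\label{Thm::main}
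Let $D\subset\C^n$ be a smoothly bounded pseudoconvex domain of finite D'Angelo type. There is an $\e>0$ with the following property. Let $1\le q\le n$, $1<p\le2$ and $s\in\R$. For every $f\in H^{s,p}_{(0,q)}(D)$ with $\db f=0$ there is a $(0,q-1)$ form $u$ such that
\begin{equation}\label{main_est}
\db u=f,\qquad \|u\|_{H^{s+\e,p}(D)}\le C_{D,s,p}\|f\|_{H^{s,p}(D)}.
\end{equation}
More precisely, \eqref{main_est} holds in degree $q$, for all these $s$ and $p$, on every smoothly bounded pseudoconvex domain which satisfies Catlin's condition $(P_q^\e)$.
\end{thm}

The spaces $H^{s,p}(D)$ are the Bessel potential spaces of Section \ref{Sec::spaces}. To state Catlin's condition, put $\delta(z)=\dist(z,bD)$, and let $\sigma_q(\lambda)$ be the sum of the $q$ smallest eigenvalues of the complex Hessian of $\lambda$.

\begin{defn}\label{Def::P}
Let $0<\e\le\frac12$. We say that $D$ satisfies $(P_q^\e)$ if each boundary point has a neighborhood $U$ and a constant $c>0$ such that, for every small $t>0$, there is a plurisubharmonic $\lambda_t\in C^2(D\cap U)$ with
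\[
|\lambda_t|\le1\ \text{ on } D\cap U,\qquad \sigma_q(\lambda_t)\ge c\,t^{-2\e}\ \text{ on } D\cap U\cap\{\delta<t\}.
\]
\end{defn}

Catlin \cite{Cat87} proved that a smoothly bounded pseudoconvex domain of finite type satisfies $(P^\e_1)$ for some $\e>0$, and he deduced a subelliptic estimate of order $\e$ for the $\db$-Neumann problem. Clearly $(P_1^\e)$ implies $(P_q^\e)$ for all $q$. The first assertion of Theorem \ref{Thm::main} therefore follows from the second.

Estimates for $p\ne2$ have so far relied on a detailed model of the boundary geometry. For finite type domains in $\C^2$, H\"older and $L^p$ Sobolev estimates for the canonical solution are due to Fefferman--Kohn \cite{FK88} and Chang--Nagel--Stein \cite{CNS92}. In higher dimensions, the $\db$-Neumann method covers diagonalizable Levi forms \cite{FKM90} and, among other cases, forms of degree $n-1$ \cite{Koe15}.

Integral formulas give sharp estimates on convex domains of finite type; see \cite{DFF99} and \cite{Yao24}. In $\C^2$, Range \cite{Ran90} obtained a kernel from Skoda's division theorem. Shi \cite{Shi24} developed this into a homotopy formula which gains $\frac1m-\eta$ derivatives on a domain of type $m$, for any prescribed $\eta>0$. His operators are bounded simultaneously on $H^{s,p}$ for all $1<p<\infty$ and $s>\frac1p$, and on the H\"older--Zygmund spaces. That paper proposes an extension to finite type domains in $\C^n$, and it is the starting point of the present one.

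For a general domain of finite type with $n\ge3$, the $L^2$ theory and the Sobolev embedding give the gain $\e-2n|\frac1p-\frac12|$, which is positive only for $p$ close to $2$. We know of no published result that gives a gain for all $1<p\le 2$. In the other direction, Du \cite{Du26} recently found finite type domains in $\C^n$, $n\ge 3$, on which the sup-norm estimate for $(0,1)$ forms fails. Our second theorem shows that two features of Theorem \ref{Thm::main} are unavoidable: the range of $p$, and the dependence of $u$ on $p$.

\begin{thm}\label{Thm::examples}
Let $n\ge3$. In each of the following cases there is a bounded pseudoconvex domain $D\subset\C^n$ of finite type, with real analytic boundary, which has the stated property for every $s\ge0$.
\begin{enumerate}[(i)]
\item Let $2<p<\infty$ and $1\le q\le n-2$. For some $\db$-closed $f\in H^{s,p}_{(0,q)}(D)$, the equation $\db u=f$ has no solution in $H^{s,p}$.
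\item Let $1<p_1<p_2<\infty$. There is no constant $C$ such that every $\db$-closed $f\in C^\infty_{(0,1)}(\ov D)$ has a solution $u$ satisfying both of the inequalities
\[
\|u\|_{H^{s,p_i}(D)}\le C\|f\|_{H^{s,p_i}(D)},\qquad i=1,2.
\]
\end{enumerate}
\end{thm}

If $p_2\le 2$ in (ii), each inequality can be achieved separately, even with a gain, by Theorem \ref{Thm::main}. No single solution operator achieves both. Thus Theorem \ref{Thm::main} cannot be proved with a kernel that is independent of $p$, as the kernel of \cite{Shi24} is.

\begin{rem}
We record three consequences of Theorem \ref{Thm::main}.
\begin{enumerate}[(a)]
\item Khanh and Zampieri \cite{KZ12} showed that an $L^2$ subelliptic estimate of order $\e$ for $(0,1)$ forms implies $(P_1^{\e'})$ for all $\e'<\e$. Hence every such estimate, however it was proved, gives \eqref{main_est} with any gain $\e'<\e$.
\item A pseudoconvex domain of type $m$ in $\C^2$ satisfies $(P_1^{1/m})$ by \cite{Cat89}. For $p\le 2$ we thus get the gain $\frac1m$ itself, for every real $s$.
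\item Since $L^1(D)\subset H^{-\eta,p}(D)$ when $\eta>2n(1-\frac1p)$, the $\db$ equation is solvable in $L^1$ on every domain of finite type. For each $\e'<\e$ the solution can be taken in $H^{\e',p}(D)$ for some $p>1$.
\end{enumerate}
\end{rem}

The proof of Theorem \ref{Thm::main} uses no support functions. We first reduce to a form with harmonic coefficients. Near a boundary point we split this form by a Calder\'on reproducing formula whose kernels are supported in an interior cone. The device is Rychkov's \cite{Ryc99}, and it enters \cite{Shi24} through his extension operator. We use the fact that each dyadic piece is again $\db$-closed. The piece of scale $t$ is solved with Catlin's weights at scales $\ge t$, which gains the factor $t^\e$, and the second convolution in the reproducing formula assembles the solutions. Patching leaves an error that is $\e$ derivatives smoother than $f$. After finitely many repetitions it can be removed by $L^2$ methods.

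To solve the dyadic pieces we need a weighted $L^p$ inequality of H\"ormander type that retains the size of $\sigma_q$. We derive it in Section \ref{Sec::weighted} by inserting the logarithm of the norm of a closed form into the weight of the Morrey--Kohn--H\"ormander identity. Weighted estimates with $p\le2$ in one variable are due to Forn\ae ss--Sibony \cite{FS91} and Berndtsson \cite{Ber92}. For \emph{holomorphic} data, the use of $\log|f|$ as a weight is a familiar way to pass from $L^2$ to $L^p$; see \cite{BP10} and \cite{Xin26}. The example for Theorem \ref{Thm::examples}(i) adapts Du's idea, that the boundary should have high contact with a singular variety, to finite $p$ and higher degree.

Our construction is not linear when $p<2$, and we have not been able to decide the following.

\begin{ques}
For a fixed $p\in(1,2)$, can the solution in Theorem \ref{Thm::main} be chosen to depend linearly on $f$?
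\end{ques}

Throughout, $p'=p/(p-1)$, and integrals of functions are taken with respect to Lebesgue measure. The symbols $\lesssim$ and $\approx$ denote comparison up to constants independent of the data and of the scale. We put $\pa_j=\pa/\pa z_j$ and $\db_j=\pa/\pa\ov z_j$. The forms $d\ov z^J$, with $J$ increasing, are orthonormal, and $\ip{\cdot}{\cdot}$ is linear in its first argument. We let $\iota_j$ be the adjoint of $d\ov z_j\wedge\cdot\,$, so that $\vt=-\sum_j\pa_j\iota_j$ is the formal adjoint of $\db$ and $\db\vt+\vt\db=-\frac14\Delta$. Convolution with the fundamental solution of $-\frac14\Delta$ is denoted by $\Gc$.

\section{Function spaces}\label{Sec::spaces}

\begin{defn}
For $s\in\R$ and $1<p<\infty$, let $H^{s,p}(\C^n)=(I-\Delta)^{-s/2}L^p(\C^n)$. The space $H^{s,p}(D)$ consists of the restrictions of its elements to $D$, with the quotient norm. Norms of forms are taken coefficientwise.
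\end{defn}

Let $D$ be smoothly bounded. We use the following standard facts; see \cite{Tri83} and \cite{BL76}.
\begin{itemize}
\item The spaces $H^{s,p}$ form a complex interpolation scale in $s$, and $H^{k,p}=W^{k,p}$ for integers $k\ge0$.
\item $\Gc$ maps compactly supported elements of $H^{s,p}(\C^n)$ to $H^{s+2,p}_{\rm loc}(\C^n)$.
\item For $1<p\le2$ there are continuous inclusions
\begin{equation}\label{embeddings}
B^s_{p,p}(\C^n)\subset H^{s,p}(\C^n),\qquad H^{s+n,p}(D)\subset H^{s,2}(D)\subset H^{s,p}(D).
\end{equation}
Here $\|g\|_{B^s_{p,p}}^p=\sum_{i\ge0}2^{isp}\|\Delta_ig\|_{L^p}^p$, where $\Delta_i$ are the Littlewood--Paley projections.
\end{itemize}

The next lemma is a well-known estimate of Hardy--Littlewood type; compare \cite{JK95}. We need it for all real $s$.

\begin{lemma}\label{Lem::harmonic}
Let $1<p<\infty$, $s\in\R$, and let $L\ge\max\{s,0\}$ be an integer. If $h\in H^{s,p}(D)$ is harmonic, then
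\[
\|\delta^{L-s}\nabla^Lh\|_{L^p(D)}\lesssim\|h\|_{H^{s,p}(D)}.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth radial function of integral one supported in the unit ball, and put $\zeta_r=r^{-2n}\zeta(\cdot/r)$. For a distribution $g$ on $\C^n$ and $z\in D$, define
\[
Tg(z)=(\nabla^L\zeta_r*g)(z),\qquad r=\delta(z)/2 .
\]
The operator $T$ is linear, and $Tg=\nabla^Lg$ if $g$ is harmonic in $D$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. If $0\le s\le L$ is an integer, then $\delta^{L-s}|Tg|\lesssim\mathcal M(\nabla^sg)$. If $s$ is a negative integer, write $g=\sum_{|\beta|\le-s}D^\beta g_\beta$ with $\|g_\beta\|_{L^p}\lesssim\|g\|_{H^{s,p}}$; then $\delta^{L-s}|Tg|\lesssim\sum\mathcal Mg_\beta$. Thus
\[
T:H^{s,p}(\C^n)\to L^p(D,\delta^{(L-s)p})
\]
is bounded for all integers $s\le L$. Complex interpolation with change of weight gives the same for all real $s\le L$. Apply this to an extension of $h$.
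\end{proof}

We also need a compactly supported version of the reproducing formula in \cite{Ryc99}.

\begin{lemma}\label{Lem::LP}
Let $\Gamma\subset\C^n\setminus\{0\}$ be a nonempty open convex cone, let $r>0$, and let $L\ge1$ be an integer. There are a compact convex set $K\subset\Gamma\cap B(0,r)$ and smooth functions $\Phi_j,\Psi_j$, $j\ge0$, supported in $-2^{-j}K$, with the following properties.
\begin{enumerate}[(i)]
\item $g=\sum_{j\ge0}\Psi_j*\Phi_j*g$ for every distribution $g$.
\item For $j\ge1$, $\Phi_j=2^{2nj}\Phi(2^j\cdot)$ and $\Psi_j=2^{2nj}\Psi(2^j\cdot)$, where all moments of $\Phi$ and $\Psi$ of order less than $L$ vanish.
\item If $1<p\le2$ and $|s|<L$, then
\[
\Big\|\sum_{j\ge0}\Psi_j*g_j\Big\|_{H^{s,p}(\C^n)}^p\lesssim\sum_{j\ge0}2^{jsp}\|g_j\|^p_{L^p(\C^n)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a closed ball $B\subset\Gamma\cap B(0,r/4)$, and let $K$ be the convex hull of $B$ and of $\{4y:y\in B\}$. Choose a smooth function $\Theta$ supported in $-B$, with integral one and with vanishing moments of orders $1,\dots,L-1$. Put $\Theta_j=2^{2nj}\Theta(2^j\cdot)$. Define $\Phi_0=\Theta$, $\Psi_0=3\Theta-2\Theta*\Theta$, and for $j\ge1$
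\[
\Phi_j=\Theta_j-\Theta_{j-1},\qquad
\Psi_j=3(\Theta_j+\Theta_{j-1})-2(\Theta_j*\Theta_j+\Theta_j*\Theta_{j-1}+\Theta_{j-1}*\Theta_{j-1}).
\]
The supports are as stated. The sum $\sum_{j\le J}\Psi_j*\Phi_j$ telescopes to the approximate identity $3\Theta_J*\Theta_J-2\Theta_J*\Theta_J*\Theta_J$, which gives (i). Since $\widehat\Theta(\xi)=1+O(|\xi|^L)$, we get (ii).

By (ii) and the smoothness of $\Psi$ and $\Psi_0$, we have $\|\Delta_i\Psi_j\|_{L^1}\lesssim2^{-L|i-j|}$. Therefore
\[
2^{is}\Big\|\Delta_i\sum_j\Psi_j*g_j\Big\|_{L^p}\lesssim\sum_j2^{-(L-|s|)|i-j|}\,2^{js}\|g_j\|_{L^p}.
\]
Young's inequality on $\ell^p$ and \eqref{embeddings} give (iii).
\end{proof}

\section{Construction of solutions with weighted bounds}\label{Sec::weighted}

In this section we prove the following auxiliary result.

\begin{prop}\label{Prop::weighted}
Let $\Omega\subset\C^n$ be a pseudoconvex open set, $1\le q\le n$ and $1<p\le2$. Let $\phi\in C^2(\Omega)$ be real, and suppose that $\sigma_q(\phi)\ge\mu$ for a positive continuous function $\mu$. For every $\db$-closed $(0,q)$ form $f$ for which the right side below is finite, there is a form $u$ with $\db u=f$ and
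\[
\int_\Omega|u|^p\mu^{1-\frac p2}e^{-\phi}\le\Big(\frac{9}{p-1}\Big)^{\frac p2}\int_\Omega|f|^p\mu^{1-p}e^{-\phi}.
\]
\end{prop}

Fix $0<\tau\le1$ and put $\kappa=1-\frac p2\in[0,\frac12)$. With a $(0,q)$ form $\alpha$ and a weight $\phi$ we associate
\begin{equation}\label{assoc}
N=|\alpha|^2+\tau,\qquad \psi=\phi+\kappa\log N,\qquad v=e^{-\psi}\alpha,\qquad V=N^{-\kappa/2}\alpha .
\end{equation}
For $0\le b<\frac12$, the map $\alpha\mapsto N^{-b}\alpha$ is a diffeomorphism of the space of $(0,q)$ covectors. Its real differential is symmetric, and
\begin{equation}\label{eigen}
\text{the eigenvalues of this differential lie in }\ [(1-2b)N^{-b},\,N^{-b}].
\end{equation}

\begin{lemma}\label{Lem::basic}
Let $U\subset\C^n$ be open, let $\phi\in C^2(U)$ be real, and let $0\le\chi\in C_c^\infty(U)$. If $V\in W^{1,2}_{\rm loc}(U)$, then
\begin{equation}\label{basic}
\int\chi^2\sigma_q(\phi)|\alpha|^2e^{-\psi}\le\frac9{p-1}\int E^2e^{-\psi},\qquad
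E:=\chi e^{\psi}|\vt v|+\chi|\db\alpha|+|\db\chi||\alpha| .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\alpha$ is smooth. Put $\beta=\chi\alpha$, $\vt_\psi\beta=e^\psi\vt(e^{-\psi}\beta)$ and $M_{jk}=\ip{\iota_j\beta}{\iota_k\beta}$. The Hermitian matrix $M$ satisfies $0\le M\le|\beta|^2I$ and has trace $q|\beta|^2$. Hence $\sum\phi_{j\ov k}M_{jk}\ge\sigma_q(\phi)|\beta|^2$. Both $|\db\beta|$ and $|\vt_\psi\beta|$ are at most $E$. The Morrey--Kohn--H\"ormander identity \cite[\S4.2]{Hor90} therefore gives
\begin{equation}\label{MKH}
\int\Big(\sum_{j,k}\psi_{j\ov k}M_{jk}+\sum_j|\db_j\beta|^2\Big)e^{-\psi}
=\int\big(|\db\beta|^2+|\vt_\psi\beta|^2\big)e^{-\psi}\le2\int E^2e^{-\psi}.
\end{equation}

We must bound the contribution of $\log N$ from below. Let
\[
a_j=\frac{\ip{\db_j\alpha}{\alpha}}N,\qquad b_j=\frac{\ip{\pa_j\alpha}{\alpha}}N,\qquad a=\sum_ja_j\,d\ov z_j,
\]
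so that $\pa_j\log N=b_j+\ov{a_j}$. Differentiating, we find
\begin{align*}
(\log N)_{j\ov k}&=\frac{\ip{\pa_j\db_k\alpha}{\alpha}+\ip{\alpha}{\pa_k\db_j\alpha}+\ip{\pa_j\alpha}{\pa_k\alpha}+\ip{\db_k\alpha}{\db_j\alpha}}N-(b_j+\ov{a_j})(a_k+\ov{b_k}),\\
\pa_ja_k&=\frac{\ip{\pa_j\db_k\alpha}{\alpha}+\ip{\db_k\alpha}{\db_j\alpha}}N-a_k(b_j+\ov{a_j}).
\end{align*}
It follows that
\begin{equation}\label{logN}
(\log N)_{j\ov k}=\pa_ja_k+\ov{\pa_ka_j}+S_{jk}-T_{jk},
\end{equation}
where
\[
S_{jk}=\frac{\ip{\pa_j\alpha}{\pa_k\alpha}}N-b_j\ov{b_k},\qquad
T_{jk}=\frac{\ip{\db_k\alpha}{\db_j\alpha}}N-\ov{a_j}a_k .
\]
The matrices $S$ and $T$ are positive semidefinite by the Cauchy--Schwarz inequality. Set
\[
G=\chi\Big(\sum_j|\db_j\alpha|^2\Big)^{1/2},\qquad A=\chi N^{1/2}|a|\le G .
\]
Then
\begin{equation}\label{ST}
\sum S_{jk}M_{jk}\ge0,\qquad \sum T_{jk}M_{jk}\le\chi^2N\operatorname{tr}T=G^2-A^2 .
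\end{equation}

For the first two terms of \eqref{logN} we integrate by parts:
\[
\int\sum_{j,k}(\pa_ja_k)M_{jk}\,e^{-\psi}
=\int\Big(\ip{a\wedge\vt_\psi\beta}{\beta}-\sum_j\ip{a\wedge\iota_j\beta}{\db_j\beta}\Big)e^{-\psi}.
\]
Since $a\wedge\iota_j\beta=a_j\beta-\iota_j(a\wedge\beta)$, we have
\[
\sum_j\ip{a\wedge\iota_j\beta}{\db_j\beta}
=\sum_ja_j\ip{\beta}{\db_j\beta}-\ip{a\wedge\beta}{\db\beta}
=A^2+\chi|\alpha|^2\sum_ja_j\pa_j\chi-\ip{a\wedge\beta}{\db\beta}.
\]
Each of the last two terms has modulus at most $AE$, and so does $\ip{a\wedge\vt_\psi\beta}{\beta}$. Together with \eqref{logN} and \eqref{ST}, this gives
\[
\int\sum_{j,k}(\log N)_{j\ov k}M_{jk}\,e^{-\psi}\ge-\int\big(2A^2+6AE+G^2-A^2\big)e^{-\psi}\ge-\int(2G^2+6GE)e^{-\psi}.
\]
Also $\sum_j|\db_j\beta|^2\ge G^2-2GE$. Insert these bounds in \eqref{MKH}, and use $\kappa\ge0$, $1-2\kappa=p-1$ and $2+6\kappa\le5$. We obtain
\[
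\int\big(\chi^2\sigma_q(\phi)|\alpha|^2+(p-1)G^2-5GE\big)e^{-\psi}\le2\int E^2e^{-\psi}.
\]
Since $(p-1)G^2-5GE\ge-\frac{25}{4(p-1)}E^2$ and $p-1\le1$, this proves \eqref{basic} for smooth $\alpha$.

Now let $V\in W^{1,2}_{\rm loc}$. By \eqref{eigen}, the forms $\alpha$ and $N^{-\kappa}\alpha$ are smooth functions of $V$ with differentials $O(1+|V|)$. So they belong to $W^{1,1}_{\rm loc}$ and the chain rule applies. Again by \eqref{eigen}, the quantities
\[
N^{-\kappa/2}\,\db\alpha\qquad\text{and}\qquad N^{\kappa/2}\,\vt(N^{-\kappa}\alpha)
\]
are linear in $\nabla V$, with coefficients that are bounded continuous functions of $V$. Hence $e^{-\psi/2}\alpha$, $e^{-\psi/2}\db\alpha$ and $e^{\psi/2}\vt v$ depend continuously in $L^2_{\rm loc}$ on $V\in W^{1,2}_{\rm loc}$. The general case follows by mollifying $V$.
\end{proof}

The regularity assumed in Lemma \ref{Lem::basic} comes from the usual difference quotient argument for equations of $p$-Laplace type.

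\begin{lemma}\label{Lem::reg}
Let $\phi\in C^2(U)$, and let $\alpha\in L^p_{\rm loc}(U)$ be $\db$-closed. Suppose that $v=\gamma+\vt\omega$, where $\gamma$ is smooth and $\omega\in W^{1,p'}_{\rm loc}(U)$. Then $V\in W^{1,2}_{\rm loc}(U)$.
\end{lemma}

\begin{proof}
The constants in this proof may depend on $\tau$, $\phi$ and $\gamma$. Put $\eta=N^{-\kappa}\alpha=e^\phi v$. Then $\eta\in L^{p'}_{\rm loc}$ and $N^\kappa\approx(1+|\eta|)^{p'-2}$. For small $y\in\C^n$ write $g_y=g(\cdot+y)$ and $D_yg=(g_y-g)/|y|$, and let $m=(1+|\eta|+|\eta_y|)^{p'-2}$. We regard $\alpha$ and $V$ as functions of $\eta$, and integrate their differentials along the segment from $\eta$ to $\eta_y$. By \eqref{eigen},
\[
\RE\ip{D_y\alpha}{D_y\eta}\gtrsim m|D_y\eta|^2,\qquad
|D_y\alpha|\lesssim m|D_y\eta|,\qquad
|D_yV|^2\lesssim m|D_y\eta|^2 .
\]

Let $0\le\chi\in C^\infty_c(U)$. The form $D_y\alpha$ is closed and lies in $L^p$ near $\supp\chi$. Hence
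\[
\int\ip{D_y\alpha}{\vt(\chi^2D_y\omega)}=0 .
\]
Since $\vt\omega=e^{-\phi}\eta-\gamma$, we have
\[
\vt(\chi^2D_y\omega)=\chi^2e^{-\phi}D_y\eta+O\big(\chi(1+|\eta_y|+|D_y\omega|)\big).
\]
These relations and the Cauchy--Schwarz inequality yield
\[
\int\chi^2|D_yV|^2\lesssim\int\chi^2m|D_y\eta|^2\lesssim\int_{\supp\chi}m\,(1+|\eta_y|+|D_y\omega|)^2 .
\]
The last integrand is at most $(1+|\eta|+|\eta_y|+|D_y\omega|)^{p'}$, whose integral stays bounded as $y\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop::weighted}]
Put $C_p=9/(p-1)$. Let $\gamma$ be a smooth $(0,q)$ form with compact support in $\Omega$, and set
\[
F=\int_\Omega|f|^p\mu^{1-p}e^{-\phi},\qquad Y=\int_\Omega|\vt\gamma|^{p'}\mu^{1-\frac{p'}2}e^{(p'-1)\phi}.
\]
It suffices to prove
\begin{equation}\label{dual}
\Big|\int_\Omega\ip f\gamma\Big|\le C_p^{1/2}F^{1/p}Y^{1/p'}.
\end{equation}
Indeed, the dual of $L^{p'}(\mu^{1-p'/2}e^{(p'-1)\phi})$ under the unweighted pairing is $L^p(\mu^{1-p/2}e^{-\phi})$. So \eqref{dual} and the Hahn--Banach theorem give a form $u$ with the required bound such that $\int\ip u{\vt\gamma}=\int\ip f\gamma$ for all $\gamma$.

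\smallskip\noindent\emph{Step 1: a variational problem.}
Choose a smooth strictly plurisubharmonic exhaustion $\rho$ of $\Omega$ with $\rho<0$ on $\supp\gamma$, and let $U=\{\rho<3\}\Subset\Omega$. For $0<\tau\le1$ put
\[
\phi_\tau=\phi+\tau^{-1}\max\{\rho,0\}^4 .
\]
We use the notation \eqref{assoc} with $\phi_\tau$ in place of $\phi$. Constants below may depend on $\gamma$, but not on $\tau$. For some $c>0$,
\begin{equation}\label{curv}
\sigma_q(\phi_\tau)\ge\mu\ \text{ on }U,\qquad \sigma_q(\phi_\tau)\ge\mu+c\tau^{-1}\ \text{ on }\{1\le\rho\le2\}.
\end{equation}

Let $Z$ be the closed subspace of $L^p_{(0,q)}(U)$ consisting of the $\db$-closed forms. The functional
\[
\alpha\longmapsto\frac1p\int_U(|\alpha|^2+\tau)^{p/2}e^{-\phi_\tau}-\RE\int_U\ip\alpha\gamma
\]
is continuous, convex and coercive on $Z$. Let $\alpha\in Z$ be a minimizer. Then $v\in L^{p'}(U)$, and the Euler--Lagrange equation reads
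\begin{equation}\label{EL}
\int_U\ip g v=\int_U\ip g\gamma\qquad\text{for all }g\in Z .
\end{equation}
Put $I=\int_UN^{p/2}e^{-\phi_\tau}$, and note that
\begin{equation}\label{Np}
|\alpha|^2e^{-\psi}\le N^{p/2}e^{-\phi_\tau}\le|\alpha|^2e^{-\psi}+\tau^{p/2}e^{-\phi}.
\end{equation}
Taking $g=\alpha$ in \eqref{EL}, and recalling that $\phi_\tau=\phi$ on $\supp\gamma$, we get $I\le C(I^{1/p}+1)$. Thus $I\le C$.

Extend $v$ by zero to $\C^n$. Taking $g=\db g_0$ in \eqref{EL}, with $g_0$ smooth on $\C^n$, shows that $\vt(v-\gamma)=0$ on $\C^n$. Hence $v-\gamma=\vt\omega$, where $\omega=\db\Gc(v-\gamma)\in W^{1,p'}_{\rm loc}$. By Lemma \ref{Lem::reg}, we may apply Lemma \ref{Lem::basic} to $\alpha$.

\smallskip\noindent\emph{Step 2: the estimate for the minimizer.}
Take $\chi=\chi_0^2$, where $\chi_0\in C_c^\infty(\{\rho<2\})$ is real and equals $1$ on $\{\rho\le1\}$. We have $\db\alpha=0$ and $\vt v=\vt\gamma$, and the supports of $\gamma$ and $\db\chi$ are disjoint. So \eqref{basic} becomes
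\[
\int\chi^2\sigma_q(\phi_\tau)|\alpha|^2e^{-\psi}\le C_p\int|\vt\gamma|^2N^\kappa e^{\phi}+C_p\int|\db\chi|^2|\alpha|^2e^{-\psi}.
\]
The form $\db\chi$ is supported in $\{1\le\rho\le2\}$, where
\[
C_p|\db\chi|^2\le C\chi\le c\tau^{-1}\chi^2+C'\tau .
\]
The term $c\tau^{-1}\chi^2$ is absorbed on the left by \eqref{curv}. The term $C'\tau$ contributes at most $C'\tau I$. Put
\[
X=\int_{\{\rho\le1\}}\mu N^{p/2}e^{-\phi_\tau}.
\]
By \eqref{Np} and H\"older's inequality, as $\tau\to0$,
\[
X\le C_p\int|\vt\gamma|^2N^\kappa e^\phi+o(1)\le C_pX^{1-\frac2{p'}}Y^{\frac2{p'}}+o(1).
\]
Since $X\le CI$ is bounded, it follows that $\limsup_{\tau\to0}X\le C_p^{p'/2}Y$.

\smallskip\noindent\emph{Step 3: conclusion.}
Take $g=f|_U$ in \eqref{EL}. Since $|v|\le N^{(p-1)/2}e^{-\phi_\tau}$, H\"older's inequality on $\{\rho\le1\}$ and on $\{1<\rho<3\}$ gives
\[
\Big|\int\ip f\gamma\Big|\le F^{1/p}X^{1/p'}+\Big(e^{-1/\tau}\int_U|f|^pe^{-\phi}\Big)^{1/p}I^{1/p'}.
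\]
Letting $\tau\to0$ proves \eqref{dual}.
\end{proof}

\section{Estimates for the \texorpdfstring{$\overline\partial$}{d-bar} equation in Sobolev spaces}\label{Sec::Sobolev}

In this section $D$ is a smoothly bounded pseudoconvex domain satisfying $(P_q^\e)$, and $1<p\le2$. Fix $z_0\in bD$, and let $\nu$ be the inner unit normal at $z_0$. Choose $r>0$ so small that the following holds on $B(z_0,4r)$. The signed distance $\delta$, taken positive in $D$, is smooth and satisfies $|\nabla\delta-\nu|\le\frac14$, and the weights $\lambda_t$ are defined on $D\cap B(z_0,4r)$ for $0<t\le4r$. Put
\[
\Omega=D\cap B(z_0,2r),\qquad \Gamma=\{y\in\R^{2n}:y\cdot\nu>\tfrac34|y|\}.
\]
Then $\Omega$ is pseudoconvex, and
\begin{equation}\label{cone}
\delta(z+y)\ge\delta(z)+\tfrac12|y|\qquad\text{for } z\in\Omega,\ y\in\Gamma,\ |y|<r .
\end{equation}
For $t>4r$ we set $\lambda_t=\lambda_{4r}$. Since $\delta<4r$ on $\Omega$, the inequalities of Definition \ref{Def::P} now hold on $\Omega$ for every $t>0$.

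We first solve the equation at a single scale.

\begin{lemma}\label{Lem::scale}
Let $c_0>0$ and $0<t\le1$. For every $\db$-closed $f\in L^p_{(0,q)}(\Omega)$ there is a form $u$ with $\db u=f$ on $\Omega$ and
\[
\|u\|_{L^p(\Omega\cap\{\delta>c_0t\})}\le Ct^\e\,\big\|(1+\delta/t)^2f\big\|_{L^p(\Omega)},
\]
where $C$ is independent of $t$ and $f$.
\end{lemma}

\begin{proof}
Let
\[
\phi=\sum_{i\ge0}2^{-i}\lambda_{2^it}-\log(\delta/t).
\]
Only finitely many different functions occur in the sum, so $\phi\in C^2(\Omega)$. Moreover $e^{-\phi}\approx\delta/t$. All the terms are plurisubharmonic, the last one by Oka's lemma. At a given point of $\Omega$, let $i\ge0$ be the least integer with $\delta<2^it$. Then $2^i\le2(1+\delta/t)$. As $\e\le\frac12$,
\[
\sigma_q(\phi)\ge c\,2^{-i}(2^it)^{-2\e}\ge\mu:=\frac c4\,t^{-2\e}(1+\delta/t)^{-2}.
\]
The two weights in Proposition \ref{Prop::weighted} satisfy
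\begin{align*}
\mu^{1-\frac p2}e^{-\phi}&\approx t^{-\e(2-p)}(1+\delta/t)^{p-2}\,\delta/t\gtrsim t^{-\e(2-p)}&&\text{where }\delta>c_0t,\\
\mu^{1-p}e^{-\phi}&\lesssim t^{2\e(p-1)}(1+\delta/t)^{2p}&&\text{on }\Omega .
\end{align*}
Since $\e(2-p)+2\e(p-1)=\e p$, the lemma follows from that proposition.
\end{proof}

\begin{prop}\label{Prop::local}
Let $s\in\R$, and let $h\in H^{s,p}_{(0,q)}(D)$ be $\db$-closed with harmonic coefficients. There is a form $u$ on $\C^n$ with $\db u=h$ on $D\cap B(z_0,r)$ and
\[
\|u\|_{H^{s+\e,p}(\C^n)}\lesssim\|h\|_{H^{s,p}(D)}.
\]
\end{prop}

\begin{proof}
Fix an integer $L>|s|+2$. Take $K,\Phi_j,\Psi_j$ from Lemma \ref{Lem::LP}, and put $c_0=\frac12\min_{y\in K}|y|$ and $t_j=2^{-j}$. By \eqref{cone},
\begin{equation}\label{shift}
\delta(z+t_jy)\ge\delta(z)+c_0t_j\qquad\text{for }z\in\Omega,\ y\in K .
\end{equation}
Extend $h$ to $\C^n$ with comparable norm, and let $f_j=\Phi_j*h$. By \eqref{shift}, the values of $f_j$ on $\Omega$ depend only on $h|_D$. In particular $\db f_j=0$ on $\Omega$. We claim that
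\begin{equation}\label{pieces}
\sum_{j\ge0}t_j^{-sp}\big\|(1+\delta/t_j)^2f_j\big\|^p_{L^p(\Omega)}\lesssim\|h\|^p_{H^{s,p}(D)}.
\end{equation}

The term $j=0$ has this bound because $\Phi_0\in C_c^\infty$. For $j\ge1$ and $z\in\Omega$ we have
\[
f_j(z)=\int_K\Phi(-y)h(z+t_jy)\,dV(y).
\]
Subtract from $y\mapsto h(z+t_jy)$ its Taylor polynomial of degree $L-1$ at a fixed point of $K$. This does not change the integral. Since $K$ is convex, the integral form of the remainder gives
\[
|f_j(z)|\le t_j^L\int_K|\nabla^Lh(z+t_jy)|\,d\varsigma(y),
\]
where $\varsigma$ is a finite measure on $K$ independent of $j$ and $z$. By \eqref{shift} and Minkowski's inequality,
\[
\big\|(1+\delta/t_j)^2f_j\big\|^p_{L^p(\Omega)}\lesssim t_j^{(L-2)p}\int_{D\cap\{\delta>c_0t_j\}}\delta^{2p}|\nabla^Lh|^p .
\]
Multiply by $t_j^{-sp}$ and sum over $j\ge1$. As $L-s-2>0$, the sum is at most $C\int_D\delta^{(L-s)p}|\nabla^Lh|^p$. Lemma \ref{Lem::harmonic} now gives \eqref{pieces}.

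Let $u_j$ be the solution of $\db u_j=f_j$ on $\Omega$ given by Lemma \ref{Lem::scale} with $t=t_j$. Let $g_j$ be equal to $u_j$ on $\Omega_j=\Omega\cap\{\delta>c_0t_j\}$ and to zero elsewhere. By \eqref{pieces},
\[
\sum_{j\ge0}2^{j(s+\e)p}\|g_j\|^p_{L^p(\C^n)}\lesssim\|h\|^p_{H^{s,p}(D)}.
\]
So $u=\sum_j\Psi_j*g_j$ satisfies the required estimate, by Lemma \ref{Lem::LP}(iii). If $z\in D\cap B(z_0,r)$, then $z+t_jK$ is a compact subset of $\Omega_j$, again by \eqref{shift}. Hence $\db(\Psi_j*g_j)=\Psi_j*f_j$ on $D\cap B(z_0,r)$. On this set we conclude that
\[
\db u=\sum_j\Psi_j*\Phi_j*h=h .\qedhere
\]
\end{proof}

\begin{prop}\label{Prop::parametrix}
Let $s\in\R$. Every $\db$-closed $f\in H^{s,p}_{(0,q)}(D)$ can be written as $f=\db u'+f'$, where $\db f'=0$ and
\[
\|u'\|_{H^{s+\e,p}(D)}+\|f'\|_{H^{s+\e,p}(D)}\lesssim\|f\|_{H^{s,p}(D)}.
\]
\end{prop}

\begin{proof}
Let $\tilde f$ be an extension of $f$ of comparable norm, supported in a fixed ball. Then
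\[
\tilde f=\db u_0+h,\qquad u_0=\vt\Gc\tilde f,\qquad h=\vt\Gc\db\tilde f .
\]
The norms of $u_0$ in $H^{s+1,p}(D)$ and of $h$ in $H^{s,p}(D)$ are bounded by $C\|f\|_{H^{s,p}(D)}$. On $D$ we have $\db h=0$ and $-\frac14\Delta h=\vt\db\tilde f=0$.

Cover $bD$ by finitely many balls $B_1,\dots,B_J$ of the form $B(z_0,r)$. Let $u_1,\dots,u_J$ be the corresponding solutions from Proposition \ref{Prop::local}. Choose $\chi_i\in C_c^\infty(B_i)$ with $\sum\chi_i=1$ near $bD$, and set $u'=u_0+\sum_{i=1}^J\chi_iu_i$. Then
\[
f':=f-\db u'=\Big(1-\sum_{i=1}^J\chi_i\Big)h-\sum_{i=1}^J\db\chi_i\wedge u_i\qquad\text{on }D .
\]
The first term is supported in a fixed compact subset of $D$, where $\|h\|_{H^{s,p}(D)}$ controls all derivatives of the harmonic form $h$. The other terms, and $u'$, are estimated by Proposition \ref{Prop::local}.
\end{proof}

We finish with Kohn's global regularity theorem \cite{Koh73}. On a smoothly bounded pseudoconvex domain, for each integer $k\ge0$ and each $q\ge1$, every $\db$-closed $g\in H^{k,2}_{(0,q)}(D)$ equals $\db w$ for some $w$ with $\|w\|_{H^{k,2}(D)}\le C_k\|g\|_{H^{k,2}(D)}$.

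\begin{proof}[Proof of Theorem \ref{Thm::main}]
Choose integers $k\ge\max\{s+\e,0\}$ and $l\ge1$ with $s+l\e\ge k+n$. Apply Proposition \ref{Prop::parametrix} $l$ times, each time to the preceding remainder. This gives $f=\db u'+g$, where $\db g=0$ and
\[
\|u'\|_{H^{s+\e,p}(D)}+\|g\|_{H^{s+l\e,p}(D)}\lesssim\|f\|_{H^{s,p}(D)}.
\]
By Kohn's theorem and \eqref{embeddings}, $g=\db w$ with
\[
\|w\|_{H^{s+\e,p}(D)}\lesssim\|w\|_{H^{k,2}(D)}\lesssim\|g\|_{H^{k,2}(D)}\lesssim\|g\|_{H^{s+l\e,p}(D)}.
\]
The form $u=u'+w$ satisfies \eqref{main_est}.
\end{proof}

\section{Construction of the counterexamples}\label{Sec::examples}

Let $1\le q\le n-2$. We use coordinates $(z,\zeta,w)\in\C^{q+1}\times\C^{n-q-2}\times\C$ and write $z=(x,y)\in\C^q\times\C$. The variable $\zeta$ is absent if $q=n-2$. Given a nonconstant homogeneous polynomial $P(z)$ and an integer $M\ge1$, define
\begin{equation}\label{domain}
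D=\{Q(z)+|\zeta|^2+|w|^2<1\},\qquad Q(z)=|P(z)|^2+\sum_{j=1}^{q+1}|z_j|^{2M}.
\end{equation}
This domain is bounded and star-shaped. Its defining function is a plurisubharmonic polynomial whose radial derivative is positive on $bD$. Thus $D$ is pseudoconvex with smooth real analytic boundary, and so it has finite type \cite{DF78,DAn82}.

For a large integer $k$, put
\[
R=k^{-\frac1{2M}},\qquad \omega_k=k^{-(n-q-1)},\qquad
\Pi_ku=\frac1{2\pi}\int_0^{2\pi}e^{-ik\theta}u(z,\zeta,e^{i\theta}w)\,d\theta .
\]
On forms, $\Pi_k$ acts coefficientwise. All constants below are independent of $k$.

\begin{lemma}\label{Lem::freq}
Let $s\ge0$ and $1<p<\infty$, and let $J>s$ be an integer. For $k\ge2J$, for $u\in H^{s,p}(D)$ and for smooth $g=g(z)$,
\begin{gather}
\|\Pi_ku\|_{L^p(D)}\lesssim k^{-s}\|u\|_{H^{s,p}(D)},\label{freq1}\\
\|w^kg\|^p_{H^{s,p}(D)}\lesssim k^{sp}\,\omega_k\sum_{j=0}^Jk^{-jp}\int_{\C^{q+1}}|\nabla^jg|^pe^{-k|P|^2/4}.\label{freq2}
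\end{gather}
\end{lemma}

\begin{proof}
By interpolation it suffices to prove both inequalities with $s$ replaced by $0$ and by $J$. For \eqref{freq1}, use Minkowski's inequality, after integrating by parts $J$ times in $\theta$ in the second case. For \eqref{freq2}, the derivatives of $w^kg$ of order at most $i\le J$ are bounded by $Ck^i|w|^{k/2}\sum_{j\le i}k^{-j}|\nabla^jg|$. Moreover,
\[
\int_{|w|^2<1-A}|w|^{kp/2}\,dV(w)\lesssim k^{-1}e^{-kA/4},\qquad 0\le A<1 .
\]
Take $A=Q(z)+|\zeta|^2$ and integrate in $\zeta$ and $z$.
\end{proof}

In each dimension we denote by $\chi$ a smooth radial function with $0\le\chi\le1$, compactly supported in the open unit ball and equal to $1$ on the ball of radius $\frac12$.

\begin{proof}[Proof of Theorem \ref{Thm::examples}(i)]
Since $p'<2$, we can choose an integer $m\ge2$ with
\begin{equation}\label{choice_m}
m+\frac{2q+2-2m}{p'}<0 .
\end{equation}
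In \eqref{domain} take $P=z_1^m+\dots+z_{q+1}^m$ and $M=2m$. Then $k^{1/2}P(z)=P(z/R^2)$. Define the smooth $\db$-closed forms
\[
f_k=w^k\,G(z/R^2)\,d\ov x_1\wedge\dots\wedge d\ov x_q,\qquad G(z)=y^{m-1}\chi(x).
\]
The integrals $\int|\nabla^jG|^pe^{-|P|^2/4}$ are finite, and $R^{-2}\le k$. So \eqref{freq2} gives
\begin{equation}\label{fk}
\|f_k\|_{H^{s,p}(D)}\lesssim k^s\big(\omega_kR^{4q+4}\big)^{1/p}.
\end{equation}

Choose a nonzero function $0\le b\in C_c^\infty((3,4))$, and consider the $(n,n-q)$ form
\[
\beta=\chi(z/R)\,\chi(k^{1/2}P)\,\chi(k^{1/2}\zeta)\,b\big(k(1-|w|^2)\big)\,\ov w^k\;
d\ov P\wedge d\ov\zeta\wedge d\ov w\wedge dz\wedge d\zeta\wedge dw .
\]
Here $dz$ and $d\zeta$ are the holomorphic volume forms. On the support of $\beta$ we have $Q+|\zeta|^2<3/k<1-|w|^2$, so this support is compact in $D$. Only the term $m\ov y^{m-1}d\ov y$ of $d\ov P$ contributes to $f_k\wedge\beta$. The resulting integrand is a constant multiple of a nonnegative function, and rescaling $z$ by $R^2$ gives
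\begin{equation}\label{pairing}
\Big|\int_Df_k\wedge\beta\Big|\approx\omega_kR^{2m-2}R^{4q+4}.
\end{equation}

Because $\beta$ contains $d\ov P\wedge d\ov\zeta\wedge d\ov w$, only the factor $\chi(z/R)$ contributes to $\db\beta$. Thus $|\db\beta|\lesssim R^{m-2}$. On the support of $\db\beta$ the variable $z$ lies in the set
\[
\{R/2\le|z|\le R,\ |P(z/R)|\le R^m\}.
\]
Since $dP\ne0$ away from the origin, this set has volume $O(R^{2q+2+2m})$. Hence
\begin{equation}\label{dbeta}
\|\db\beta\|_{L^{p'}}\lesssim R^{m-2}\big(\omega_kR^{2q+2+2m}\big)^{1/p'}.
\end{equation}

Suppose that every closed form in $H^{s,p}_{(0,q)}(D)$ has a solution in $H^{s,p}$. By the open mapping theorem there are forms $u_k$ with $\db u_k=f_k$ and $\|u_k\|_{H^{s,p}}\lesssim\|f_k\|_{H^{s,p}}$. The coefficients of $\db\beta$ are $\ov w^k$ times functions invariant under rotation of $w$. Therefore \eqref{freq1} gives
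\[
\Big|\int f_k\wedge\beta\Big|=\Big|\int u_k\wedge\db\beta\Big|=\Big|\int\Pi_ku_k\wedge\db\beta\Big|
\lesssim k^{-s}\|f_k\|_{H^{s,p}(D)}\|\db\beta\|_{L^{p'}}.
\]
By \eqref{fk}--\eqref{dbeta}, this says that $R^{m+(2q+2-2m)/p'}$ stays bounded as $R\to0$, contrary to \eqref{choice_m}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm::examples}(ii)]
Now $q=1$. Since $p_1<p_2$, there are positive integers $\ell$ and $m$ with
\[
(\ell+2)p_1<2m-2<(\ell-2)p_2 .
\]
The numbers $e_i=\ell p_i+2-2m$ then satisfy $e_1<-2p_1$ and $e_2>2p_2$. In \eqref{domain} take $P=x^my$ and $M=3m+1$, so that $D$ is a complete Reinhardt domain. Let
\[
U_k=w^kx^\ell\chi(x/R^2),\qquad f_k=\db U_k .
\]
On the support of $f_k$ we have $|x|\approx R^2$. Also $\int_\C e^{-k|x^my|^2/4}\,dV(y)\approx k^{-1}|x|^{-2m}$. Hence \eqref{freq2} gives
\begin{equation}\label{fk2}
\|f_k\|^{p_i}_{H^{s,p_i}(D)}\lesssim k^{sp_i}\,\omega_kk^{-1}R^{2e_i-2p_i},\qquad i=1,2 .
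\end{equation}

Suppose that $\db u_k=f_k$ and that $u_k$ satisfies both inequalities of the theorem, with $C$ independent of $k$. The function $u_k-U_k$ is holomorphic, so it is given by a power series on $D$. Averaging $u_k$ over the $n$-torus against the character of $w^kx^\ell$ therefore produces
\[
\tilde u_k=w^kx^\ell\big(\chi(x/R^2)+c_k\big)
\]
for some $c_k\in\C$. By Minkowski's inequality, \eqref{freq1} and \eqref{fk2},
\begin{equation}\label{uk2}
\|\tilde u_k\|^{p_i}_{L^{p_i}(D)}\le\|\Pi_ku_k\|^{p_i}_{L^{p_i}(D)}\lesssim\omega_kk^{-1}R^{2e_i-2p_i}.
\end{equation}

For $R^3\le t\le R$, let
\[
E_t=\big\{t/2<|x|<t,\ \ |y|<k^{-1/2}t^{-m},\ \ |\zeta|^2<1/k,\ \ 4/k<1-|w|^2<5/k\big\}.
\]
On $E_t$ we have $|P|^2<1/k$ and $|x|,|y|<R$. Hence $E_t\subset D$. Furthermore,
\[
\int_{E_t}|w^kx^\ell|^{p_i}\approx\omega_kk^{-1}t^{e_i}.
\]
For large $k$, the cutoff $\chi(x/R^2)$ equals $1$ on $E_{R^3}$ and $0$ on $E_R$. Apply \eqref{uk2} with $i=1$ on $E_{R^3}$, and with $i=2$ on $E_R$. We get
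\[
|1+c_k|^{p_1}\lesssim R^{-e_1-2p_1},\qquad |c_k|^{p_2}\lesssim R^{e_2-2p_2}.
\]
Both exponents are positive. Thus $c_k\to-1$ and $c_k\to0$ as $k\to\infty$, a contradiction.
\end{proof}

\begin{thebibliography}{FKM90}

\bibitem[Ber92]{Ber92} B. Berndtsson, \emph{Weighted estimates for $\db$ in domains in $\C$}, Duke Math. J. \textbf{66} (1992), 239--255.

\bibitem[BL76]{BL76} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces. An introduction}, Springer, 1976.

\bibitem[BP10]{BP10} B. Berndtsson and M. P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.

\bibitem[Cat87]{Cat87} D. Catlin, \emph{Subelliptic estimates for the $\db$-Neumann problem on pseudoconvex domains}, Ann. of Math. (2) \textbf{126} (1987), 131--191.

\bibitem[Cat89]{Cat89} D. Catlin, \emph{Estimates of invariant metrics on pseudoconvex domains of dimension two}, Math. Z. \textbf{200} (1989), 429--466.

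\bibitem[CNS92]{CNS92} D.-C. Chang, A. Nagel and E. M. Stein, \emph{Estimates for the $\db$-Neumann problem in pseudoconvex domains of finite type in $\C^2$}, Acta Math. \textbf{169} (1992), 153--228.

\bibitem[D'A82]{DAn82} J. P. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. (2) \textbf{115} (1982), 615--637.

\bibitem[DF78]{DF78} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. (2) \textbf{107} (1978), 371--384.

\bibitem[DFF99]{DFF99} K. Diederich, B. Fischer and J. E. Forn\ae ss, \emph{H\"older estimates on convex domains of finite type}, Math. Z. \textbf{232} (1999), 43--61.

\bibitem[Du26]{Du26} Y.-H. Du, \emph{Failure of bounded $\db$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127.

\bibitem[FK88]{FK88} C. Fefferman and J. J. Kohn, \emph{H\"older estimates on domains of complex dimension two and on three-dimensional CR manifolds}, Adv. Math. \textbf{69} (1988), 223--303.

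\bibitem[FKM90]{FKM90} C. Fefferman, J. J. Kohn and M. Machedon, \emph{H\"older estimates on CR manifolds with a diagonalizable Levi form}, Adv. Math. \textbf{84} (1990), 1--90.

\bibitem[FS91]{FS91} J. E. Forn\ae ss and N. Sibony, \emph{On $L^p$ estimates for $\db$}, Proc. Sympos. Pure Math. \textbf{52}, Part 3, Amer. Math. Soc., 1991, 129--163.

\bibitem[H\"or90]{Hor90} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[JK95]{JK95} D. Jerison and C. E. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. \textbf{130} (1995), 161--219.

\bibitem[Koe15]{Koe15} K. D. Koenig, \emph{Maximal hypoellipticity for the $\db$-Neumann problem}, Adv. Math. \textbf{282} (2015), 128--219.

\bibitem[Koh73]{Koh73} J. J. Kohn, \emph{Global regularity for $\db$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

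\bibitem[KZ12]{KZ12} T. V. Khanh and G. Zampieri, \emph{Necessary geometric and analytic conditions for general estimates in the $\db$-Neumann problem}, Invent. Math. \textbf{188} (2012), 729--750.

\bibitem[Ran90]{Ran90} R. M. Range, \emph{Integral kernels and H\"older estimates for $\db$ on pseudoconvex domains of finite type in $\C^2$}, Math. Ann. \textbf{288} (1990), 63--74.

\bibitem[Ryc99]{Ryc99} V. S. Rychkov, \emph{On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains}, J. London Math. Soc. (2) \textbf{60} (1999), 237--257.

\bibitem[Shi24]{Shi24} Z. Shi, \emph{Sobolev and H\"older estimates for the $\db$ equation on pseudoconvex domains of finite type in $\C^2$}, arXiv:2410.07655.

\bibitem[Tri83]{Tri83} H. Triebel, \emph{Theory of function spaces}, Birkh\"auser, 1983.

\bibitem[Xin26]{Xin26} X. Xing, \emph{The $H^p$-Corona theorem on bounded pseudoconvex domains with $C^2$ boundary}, arXiv:2611.30323.

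\bibitem[Yao24]{Yao24} L. Yao, \emph{Sobolev and H\"older estimates for homotopy operators of the $\db$-equation on convex domains of finite multitype}, J. Math. Anal. Appl. \textbf{538} (2024), 128238.

\end{thebibliography}
\end{document}
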